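\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\HH{\mathbb{H}}
\def\M{\mathcal{M}}
\def\cP{\mathcal{P}}
\def\E{\mathcal{E}}
\def\F{\mathcal{F}}
\def\K{\mathcal{K}}
\def\V{\mathcal{V}}
\def\bS{\mathbf{S}}
\def\bN{\mathbf{N}}
\def\be{\mathbf{e}}
\def\Lb{\underline{L}}
\def\pb{\overline{\partial}}
\def\les{\lesssim}
\def\eps{\varepsilon}
\def\II{\mathrm{I\!I}}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Large wave maps]{On the long time dynamics of large wave maps in two space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

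\begin{abstract}
Wave maps from $\R^{2+1}$ to a compact manifold are globally regular below the energy of the lightest harmonic sphere, but decay rates for large solutions have been known only under symmetry. We prove, without symmetry, that these solutions decay like linear waves if their data are smooth and decay faster than $|x|^{-1/2}$. For global solutions of any energy with such data, we construct the radiation and show that no other energy stays near the light cone. For spheres and other homogeneous targets this gives soliton resolution at infinite time, along a sequence of times.
\end{abstract}
\maketitle

A wave map in two space dimensions which exists for all time is expected to split into finitely many solitons and a radiative part which fades like a free wave. When the energy is too low for a soliton, only the radiative part should be present. The large data regularity theory was completed around 2010. It measures solutions in translation invariant norms, so it gives no rates, and it does not separate the radiation from the solitons. This paper addresses both questions for data which decay at spatial infinity.

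\bigskip

Let $\M\subset\R^m$ be a smooth closed submanifold with second fundamental form $\II$, and let $\Box=-\partial_t^2+\Delta$. A map $\phi$ from a domain of $\R^{2+1}$ to $\M$ is a \emph{wave map} if
\begin{equation}\label{WM}
\Box\phi=\II(\phi)(\partial^\alpha\phi,\partial_\alpha\phi).
\end{equation}
The equation is invariant under translations, Lorentz transformations and dilations. It conserves the energy
\[
E[\phi]=\frac12\int_{\R^2}|\partial\phi|^2dx,\qquad \partial=(\partial_t,\nabla).
\]
Let $E_*\in(0,\infty]$ be the infimum of the energies of the nonconstant finite energy harmonic maps $\omega:\R^2\to\M$. Each such map and each velocity $|\ell|<1$ give a \emph{soliton}
\[
\omega^\ell(t,x)=\omega\big(\Lambda_\ell(x-\ell t)\big),\qquad \Lambda_\ell=(\mathrm{Id}-\ell\otimes\ell)^{-\frac12},
\]
whose energy is $(1-|\ell|^2)^{-\frac12}E[\omega]\geq E_*$.

\bigskip

Global regularity for small energy is due to Tao \cite{Tao2} for spheres and to Tataru \cite{Tataru} for general targets. Sterbenz-Tataru \cite{ST1,ST2} extended it to all energies below $E_*$. Hyperbolic targets were treated independently by Krieger-Schlag \cite{KS} and Tao \cite{Tao37}. These works also bound a scale invariant spacetime norm of the solution, which is the sense in which it scatters.

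\medskip

Pointwise decay of large wave maps was proved in 1993 by Christodoulou and Tahvildar-Zadeh \cite{CTZ}, for spherically symmetric maps and under a convexity condition on the target. For the equivariant case see Shatah and Tahvildar-Zadeh \cite{STZ}, and for scattering of spherically symmetric maps into general targets see Nahas \cite{Nahas}. Without symmetry, the decay estimates known to us require data which are small in a high Sobolev norm; see Wong \cite{Wong}.

\medskip

Above the threshold $E_*$, soliton resolution is known for equivariant maps, by the works of C\^ote \cite{Cote}, Jia-Kenig \cite{JK}, Duyckaerts-Kenig-Martel-Merle \cite{DKMM} and Jendrej-Lawrie \cite{JL}. Without symmetry, Sterbenz-Tataru \cite{ST2} extract one soliton from a solution which fails to scatter. For spheres, Grinis \cite{Grinis} showed that along a sequence of times all the energy strictly inside the light cone is carried by solitons. His decomposition leaves an unidentified term which concentrates on the cone. Duyckaerts-Jia-Kenig-Merle \cite{DJKM} single out this null concentration as the new difficulty in the absence of symmetry. They exclude it at finite time blow-up for maps into $\mathbb S^2$ with energy slightly above $E_*$, and they leave open the case of global solutions which do not scatter.

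\medskip

We treat global solutions with no restriction on symmetry, energy or target. The strategy comes from the work of Yang-Yu \cite{YY} on the Maxwell-Klein-Gordon equations. They solve the equations perturbatively outside a distant light cone, pass to a hyperboloid whose end lies in that region, and change the metric conformally in its future. Decay then becomes a question of local regularity, which a known theorem on rough solutions answers. Wave maps in $2+1$ dimensions are not conformally invariant and their energy is critical, so the last part of this scheme has to be rebuilt.

\section{Introduction to the main results}

We fix the following notation.
\begin{itemize}
\item $(r,\theta)$ are polar coordinates, $u=t-r$, $v=t+r$, $u_+=1+|u|$ and $v_+=1+|v|$.
\item $L=\partial_t+\partial_r$, $\Lb=\partial_t-\partial_r$, $\pb=(L,r^{-1}\partial_\theta)$ and $Q(f,g)=\partial^\alpha f\,\partial_\alpha g$.
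\item $Y$ is any of the fields $S=t\partial_t+r\partial_r$, $\partial_\theta$, $t\partial_i+x_i\partial_t$. The letter $Z$ stands for a field $Y$ or a translation $\partial_\alpha$. Products are written $Y^I$ and $Z^I$.
\end{itemize}
For $t\geq0$ we have the classical inequalities
\begin{equation}\label{vf}
|u||\partial f|+v|\pb f|\les\sum_Y|Yf|,\qquad |Q(f,g)|\les|\pb f||\partial g|+|\partial f||\pb g|.
\end{equation}

\subsection{The main theorems}
We consider smooth data $(\phi_0,\phi_1)=(\phi,\partial_t\phi)|_{t=0}$ such that, for some $p\in\M$ and some $a_0>\frac12$,
\begin{equation}\label{data}
|\nabla^k(\phi_0-p)|+(1+r)|\nabla^k\phi_1|\leq C_k(1+r)^{-a_0-k}\qquad\text{for all }k\geq0.
\end{equation}
The constants $C_k$ are arbitrary. If $a_0>1$ we set $b=\frac12$. Otherwise $b$ is any number with $0<b<a_0-\frac12$.

\begin{theorem}[\bf Decay and radiation]\label{main}
Let $\phi:[0,\infty)\times\R^2\to\M$ be a smooth wave map whose data satisfy \eqref{data}. There is a finite energy solution $\phi_L$ of $\Box\phi_L=0$, with values in $T_p\M$, such that the following hold.
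\begin{enumerate}
\item For every $U<\infty$ and every $I$,
\begin{equation}\label{decay}
|Z^I(\phi-p)|\leq C_{I,U}\,v_+^{-\frac12}u_+^{-b}\qquad\text{in }\{u\leq U\}.
\end{equation}
Along outgoing null rays, $r^{\frac12}(\phi-p)$ converges to a smooth radiation field $\Psi(u,\theta)$.
\item For some $\kappa<1$ depending only on $E[\phi]$ and $\M$,
\begin{equation}\label{nonull}
\lim_{t\to\infty}\int_{|x|\geq\kappa t}|\partial\phi-\partial\phi_L|^2(t,x)\,dx=0.
\end{equation}
\item Either $E[\phi]\geq E[\phi_L]+E_*$, or \eqref{decay} holds with $U=\infty$ and $\|\partial(\phi-\phi_L)(t)\|_{L^2(\R^2)}\to0$. In the second case, if $a_0>1$, then $(t^2-r^2)^{\frac12}(\phi-p)$ has a limit as $u\to\infty$.
\end{enumerate}
\end{theorem}

By \cite[Theorem 1.3 and Corollary 1.4]{ST2}, smooth data of energy less than $E_*$ have global smooth solutions. We thus obtain an unconditional statement.

\begin{corollary}\label{cor}
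If the data satisfy \eqref{data} and have energy less than $E_*$, then the solution is global and
\[
|Z^I(\phi-p)|\leq C_I\,v_+^{-\frac12}u_+^{-b},\qquad
|\partial\phi|\leq C\,v_+^{-\frac12}u_+^{-1-b},\qquad
|\pb\phi|\leq C\,v_+^{-\frac32}u_+^{-b}
\]
for all $t\geq0$. If $\M$ carries no harmonic sphere, for instance if it has nonpositive curvature, the energy is unrestricted.
\end{corollary}

We call $\M$ \emph{homogeneous} if it is an orbit of a closed subgroup of $O(m)$. Round spheres are examples. By Moore \cite{Moore}, every compact Riemannian homogeneous space is isometric to such an orbit.

\begin{theorem}[\bf Soliton resolution]\label{resolution}
In Theorem \ref{main}, assume that $\M$ is homogeneous, and let $T_n\to\infty$. After passing to a subsequence, there are times $t_n\in[T_n,2T_n]$, an integer $N\geq0$, solitons $\omega_j^{\ell_j}$, centres $x_n^j$ and scales $\lambda_n^j$ such that
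\[
\Big\|\partial\phi(t_n)-\partial\phi_L(t_n)-\sum_{j=1}^N\frac1{\lambda_n^j}\big(\partial\omega_j^{\ell_j}\big)\Big(0,\frac{\cdot-x_n^j}{\lambda_n^j}\Big)\Big\|_{L^2(\R^2)}\longrightarrow0.
\]
Moreover $x_n^j/t_n\to\ell_j$, $\lambda_n^j/t_n\to0$, and for $i\neq j$
\begin{equation}\label{orth}
\frac{\lambda_n^i}{\lambda_n^j}+\frac{\lambda_n^j}{\lambda_n^i}+\frac{|x_n^i-x_n^j|}{\lambda_n^i}\longrightarrow\infty.
\end{equation}
\end{theorem}

\begin{remark}
The rate $v_+^{-1/2}u_+^{-1/2}$ is optimal. It is attained by composing a geodesic with a scalar free wave whose compactly supported initial velocity has nonzero mean.
\end{remark}

\begin{remark}
A finite energy harmonic map extends smoothly to $\mathbb S^2$ \cite{SaU}, so every soliton satisfies \eqref{data} with $a_0=1$. Both alternatives in Theorem \ref{main}(3) therefore occur when $E_*<\infty$. This $r^{-1}$ tail is the counterpart of the charge in \cite{YY}.
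\end{remark}

\begin{remark}
Corollary \ref{cor} also holds for hyperbolic space, as one sees by projecting to a compact quotient and lifting back.
\end{remark}

\subsection{An outline of the proof: steps, obstacles and ideas}

\subsubsection{The three steps}
\begin{itemize}
\item[Step 1] Outside a distant light cone the solution is small, and weighted energy estimates control it. We cut it off across a null strip in this region. The resulting map is constant near infinity on the hyperboloids of a slightly larger cone.
\item[Step 2] The inside of that cone is conformal to $\R\times\HH$, where $\HH$ is the hyperbolic plane, and \eqref{WM} becomes a damped equation there. We show that a solution with small energy on one slice $\{s\}\times\HH$ obeys the sharp decay estimates. Its usual energy and its higher norms may be large.
\item[Step 3] For an arbitrary global solution, the energy on $\HH$ gathers at finitely many points in a fixed compact set. At a late time we cut these points out and apply Step 2 to what is left. The new solution agrees with $\phi$ in a region $\{u\leq U\}$, and $U\to\infty$ as the cut is made later.
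\end{itemize}

\subsubsection{The obstacles and the ideas which remove them}
\begin{enumerate}
\item \emph{Infinitely many local steps.} The cylinder is not compact, and each use of the critical small energy theory loses a constant factor in $H^3$. This gives only an exponentially growing bound. However, the energy decays exponentially, and the Besov norm which makes the equation perturbative exceeds the energy norm only by a logarithm of the $H^3$ norm. So the Besov norm decays as well, and the growth rate can be lowered repeatedly.
\item \emph{Small energy does not confine the map to a chart.} Decay of the energy requires the multiplier $\phi-p$, which does not annihilate the nonlinearity. We control the resulting term by an $H^{-3/4}$ estimate for $\Box\phi$ which is quadratic in the energy norm.
\item \emph{Energy between the radiation and the solitons.} The radiation field does not see energy in the region $1\ll u\ll t$. Step 2 bounds $\iint u|\partial_u\Psi|^2$ for the cut solution by its energy on $\HH$, with a uniform constant. This shows that the region is asymptotically empty.
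\end{enumerate}

\subsection{Further discussions}
Several ingredients are borrowed. The monotonicity of the energy on $\HH$ goes back to Grillakis \cite{Grillakis} and is central in \cite{Tao37,ST2}. Lemma \ref{compact}, the exclusion of self-similar limits and the extraction of one soliton are versions of arguments in \cite{ST2}. The use of the inversion to read off decay goes back to Christodoulou \cite{Chr}. For spheres, the interior decomposition in Section \ref{sec:res} is essentially the theorem of Grinis \cite{Grinis}. We include a short proof which covers homogeneous targets. What is new in Theorem \ref{resolution} is that the remaining term is a free wave.

We do not treat finite time blow-up or data which merely have finite energy. We do not claim that the solitons in Theorem \ref{resolution} are independent of the sequence. The constants in \eqref{decay} depend on the solution through a compactness argument and are not explicit.

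\section{Preparations}

\subsection{The small energy theory}
Let $P_k$ be the Littlewood-Paley projections in $x$, and write $f_k=P_kf$. We use the solution space $\bS$ and the source space $\bN$ of \cite{Tao2,Tataru,ST1} on the time interval $[0,5]$. The norm $\|f\|_{\bS}^2=\|f\|_{L^\infty}^2+\sum_k\|f_k\|_{\bS}^2$ controls the energy: $\|\partial f_k\|_{L^\infty L^2}\les\|f_k\|_{\bS}$. Apart from this we need only the following estimates from \cite[Proposition 2.3]{ST1}, in which $\delta_*>0$ is a small absolute constant.
\begin{itemize}
\item[(S1)] $\|f_k\|_{\bS}\les\|\partial f_k(0)\|_{L^2}+\|\Box f_k\|_{\bN}$ and $\|F\|_{\bN}\les\|F\|_{L^1L^2}$.
\item[(S2)] $\|P_k(f_{<k-10}F_j)\|_{\bN}\les\|f\|_{\bS}\|F_j\|_{\bN}$ and $\|P_k(f_iF_j)\|_{\bN}\les\|f_i\|_{\bS}\|F_j\|_{\bN}$.
\item[(S3)] For $i\leq j$,
\begin{align*}
\|P_kQ(f_i,g_j)\|_{\bN}&\les2^{-\delta_*(j-k)}\|f_i\|_{\bS}\|g_j\|_{\bS},\\
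\|P_kQ(f_i,g_j)\|_{L^2L^2}&\les2^{\frac i2}2^{-(\frac12+\delta_*)(j-k)}\|f_i\|_{\bS}\|g_j\|_{\bS}.
\end{align*}
\item[(S4)] Let $G$ be bounded with all its derivatives, and let $\|f\|_{\bS}\les1$. Then $\|G(f)\|_{\bS}\les1$. If also $\|f_k\|_{\bS}\leq d_k$, where $2^{-\delta_*}d_{k+1}\leq d_k\leq8d_{k+1}$, then $\|P_kG(f)\|_{\bS}\les d_k$.
\end{itemize}

\begin{theorem}[Tataru \cite{Tataru}; see also {\cite[Theorem 1.1]{ST1}}]\label{small}
Consider smooth data, equal to $(p',0)$ outside a compact set for some $p'\in\M$. If $\eps=\|\partial\phi(0)\|_{L^2}$ is small enough, depending on $\M$, then the solution is global and smooth, and
\[
\sup_t\|\partial\phi(t)\|_{H^2}\les\|\partial\phi(0)\|_{H^2},\qquad\sum_k\|\phi_k\|_{\bS}^2\les\eps^2.
\]
\end{theorem}

We now turn these facts into local statements in ordinary Sobolev spaces. Define
\[
B=\{|t|<1,\ |x|<1\},\qquad B^-=\{-4<t<-3,\ |x|<7\},\qquad B^+=\{-4<t<1,\ |x|<7\}.
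\]
Sobolev norms on these sets include time derivatives.

\begin{lemma}[Local estimates]\label{local}
There is $\eps_1>0$, depending only on $\M$, with the following property. Let $\phi$ be a smooth wave map on the closure of $B^-$, with
\[
\eps:=\|\partial\phi\|_{L^2(B^-)}\leq\eps_1,\qquad M:=\|\partial\phi\|_{H^2(B^-)}.
\]
Then there is a smooth wave map $\phi'$ on $\R^{2+1}$ with the same data as $\phi$ on a disc $\{t_*\}\times\{|x|\leq6\}$, $-4<t_*<-3$, such that:
\begin{itemize}
\item[(a)] $\|\partial\phi'\|_{H^2(B)}\les M$.
\item[(b)] $|\int f\cdot\Box\phi'|\les\eps^2\|f\|_{H^{3/4}}$ for all $f$ with compact support in $B$.
\item[(c)] If $\beta:=\eps\log(2M/\eps)\leq\eps_1$, there is a smooth $z$ with $\Box z=\Box\phi'$ and $\|z\|_{H^3(B)}\les\beta M$.
\end{itemize}
If $\phi$ is a smooth wave map on all of $B^+$, then $\phi'=\phi$ in $B$.
\end{lemma}

\begin{proof}
By Chebyshev's inequality there is a time $t_*$ at which the $L^2$ and $H^2$ norms of $\partial\phi(t_*)$ on $\{|x|<7\}$ are at most $2\eps$ and $2M$. We extend the data from $\{|x|\leq6\}$ by Lemma \ref{extension} and solve by Theorem \ref{small}. The last assertion is finite speed of propagation. From now on we write $\phi$ for $\phi'$ and work on $[t_*,t_*+5]$.

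In $\R^2$ we have the Gagliardo-Nirenberg inequalities
\begin{equation}\label{GN}
\|V\|_{L^\infty}\|V\|_{H^1}\les\|V\|_{L^2}\|V\|_{H^2},\qquad\|V\|_{L^6}^3\les\|V\|_{L^2}^2\|V\|_{H^2}.
\end{equation}
We apply them to $V=\partial\phi$ and use \eqref{WM} to eliminate $\partial_t^2\phi$. This gives
\begin{equation}\label{crude}
\|\Box\phi\|_{L^\infty H^1}+\|\partial_t\Box\phi\|_{L^\infty L^2}\les\eps M.
\end{equation}
Together with Theorem \ref{small} this proves (a).

Write $\Box\phi=GF$, where $G=\II(\phi)$ and $F$ is the matrix $Q(\phi^a,\phi^b)$. By (S3), $\|F_k\|_{L^2L^2}\les2^{k/2}\eps^2$. Since $G$ is bounded and $\|G_j\|_{L^\infty L^2}\les2^{-j}$, Bernstein's inequality gives
\[
\|P_k(GF)\|_{L^2L^2}\les\sum_{j\leq k+5}2^{\frac j2}\eps^2+\sum_{j>k+5}2^k2^{-j}2^{\frac j2}\eps^2\les2^{\frac k2}\eps^2.
\]
This implies (b).

For (c), we first note that
\[
\|\phi_k\|_{\bS}\les\min\big(2^k\eps,\ \eps,\ 2^{-k}M\big).
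\]
The first bound follows from (S1) and Bernstein's inequality, because $\partial\phi(t_*)$ and $\Box\phi(t)$ are $O(\eps)$ in $L^1(\R^2)$. The third follows from (S1) and \eqref{crude}. Hence $\sum_k\|\phi_k\|_{\bS}\les\beta$. Define
\[
d_k=\sum_{j\leq k}2^{-3(k-j)}\|\phi_j\|_{\bS}+\sum_{j>k}2^{-\delta_*(j-k)}\|\phi_j\|_{\bS},\qquad D=\|2^{2k}d_k\|_{\ell^2}.
\]
Then $\sum_kd_k\les\beta$ and $D\les\big\|2^{2k}\|\phi_k\|_{\bS}\big\|_{\ell^2}$. The last norm is finite by (S1), since $\Box\phi\in L^1H^2$.

By (S4) and (S3), $\|G_k\|_{\bS}\les d_k$ and $\|F_k\|_{\bN}\les\beta d_k$. We split $G$ into frequencies below, comparable to and above $2^k$, and use (S2):
\[
\|P_k\Box\phi\|_{\bN}\les\beta d_k+d_k\sum_j\beta d_j+\sum_{j>k}\beta d_j^2\les\beta\sum_{j\geq k}d_j.
\]
Thus $\big\|2^{2k}\|P_k\Box\phi\|_{\bN}\big\|_{\ell^2}\les\beta D$. By (S1), $D\les M+\beta D$, so $D\les M$. Let $z$ solve $\Box z=\Box\phi$ with zero data at $t_*$. Then (S1) gives $\|\partial z\|_{L^\infty\dot H^2}\les\beta M$. The lower norms and the higher time derivatives of $z$ are bounded by \eqref{crude} and the equation, since $\eps\les\beta$.
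\end{proof}

\begin{lemma}[Compactness, after \cite{ST2}]\label{compact}
Let $\phi_n$ be smooth wave maps on the closure of $B^+$ with $\|\partial\phi_n\|_{L^2(B^-)}\leq\eps_1$. Suppose that $X\phi_n\to0$ in $L^2(B)$ for a smooth timelike vector field $X$. Then a subsequence converges strongly in $H^1_{\rm loc}(B)$.
\end{lemma}

\begin{proof}
By the energy inequality we may assume that $\phi_n\rightharpoonup\phi_\infty$ in $H^1(B)$. Put $g_n=\phi_n-\phi_\infty$ and let $0\leq\chi\in C_c^\infty(B)$. Then $\chi g_n\to0$ in $H^{3/4}$. By Lemma \ref{local}(b),
\[
\int\chi\,\partial^\alpha g_n\cdot\partial_\alpha g_n=-\int\chi g_n\cdot\Box\phi_n+o(1)=o(1).
\]
Since $X$ is timelike, $|\partial g_n|^2\les\partial^\alpha g_n\cdot\partial_\alpha g_n+C|Xg_n|^2$ on the support of $\chi$. As $Xg_n\to0$, the claim follows.
\end{proof}

\subsection{The conformal picture}\label{sec:conf}
In the cone $\{t>r\}$ we write
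\[
t=e^s\cosh y,\qquad r=e^s\sinh y,\qquad\tau=e^s=\sqrt{t^2-r^2}.
\]
Then $u=e^{s-y}$, $v=e^{s+y}$ and $S=\partial_s$. The Minkowski metric is $\tau^2(-ds^2+h)$, where $h=dy^2+\sinh^2y\,d\theta^2$ is the metric of $\HH$. On $\HH$, the symbols $\nabla$ and $\Delta$ and all integrals refer to $h$. We set
\[
\cP=-\tau^2\Box=\partial_s^2+\partial_s-\Delta.
\]
The fields $Y$ are Killing fields of $-ds^2+h$ and commute with $\cP$. They control covariant derivatives: $|\nabla^kf|\les\sum_{|I|\leq k}|Y^If|$. We shall use
\begin{equation}\label{poincare}
\|f\|_{L^2(\HH)}\leq2\|\nabla f\|_{L^2(\HH)},\qquad|f|\les e^{-\frac y2}\big(\|f\|_{H^2(\HH)}+\|\partial_\theta f\|_{H^2(\HH)}\big).
\end{equation}
The first inequality is the spectral gap. For $y\geq1$ the second is the one dimensional Sobolev inequality, applied in $y$ and then in $\theta$.

Put $X[V]=\|V\|_{H^3(\HH)}+\|\partial_sV\|_{H^2(\HH)}$. We have $e^{s/2}\cP V=(\partial_s^2-\Delta-\frac14)(e^{s/2}V)$ and $-\Delta-\frac14\geq0$. The spectral theorem therefore gives
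\begin{equation}\label{linear}
X[V](s)\les(1+s-s_1)e^{-\frac{s-s_1}2}X[V](s_1)+\int_{s_1}^s(1+s-s')e^{-\frac{s-s'}2}\|\cP V(s')\|_{H^2(\HH)}ds'.
\end{equation}

For a point $q$ of the cone, let $g_q$ be a product of a dilation and a Lorentz transformation which maps $(1,0,0)$ to $q$. It preserves \eqref{WM}, the operator $\cP$ and the Riemannian metric $ds^2+h$. For $0<\rho\leq10^{-2}$ we use the chart
\[
(t,x)\mapsto g_q(1+\rho t,\rho x),
\]
and we call $B_q$ and $B_q^\pm$ the images of $B$ and $B^\pm$. Except in Proposition \ref{concentration}, we take $\rho=10^{-2}$. Sobolev norms in these charts are then equivalent to those of $ds^2+h$, uniformly in $q$. Moreover
\begin{equation}\label{boxes}
|s-s(q)|\leq2\rho\ \text{ on }B_q,\qquad-5\rho\leq s-s(q)\leq-3\rho\ \text{ on }B_q^-,\qquad\tfrac34\leq\frac u{u(q)}\leq\tfrac43\ \text{ on }B_q^+.
\end{equation}
We fix a maximal $\frac\rho4$-separated set of points $q$ in $\R\times\HH$. The corresponding sets $B_q^+$ have bounded overlap, and there is a partition of unity $\chi_q\in C_c^\infty(B_q)$ with uniformly bounded derivatives. We write $\eps_q,M_q,\beta_q$ for the quantities of Lemma \ref{local} in the chart at $q$.

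\section{The analysis in the exterior region}

From now on $\phi$ is the wave map of Theorem \ref{main}. We fix $a\neq1$ such that
\[
\tfrac12<a<\min(a_0,\tfrac32),\qquad b=\min(a-\tfrac12,\tfrac12).
\]
In the normal coordinates $W=\exp_p^{-1}\phi$ the equation is cubic:
\begin{equation}\label{normal}
\Box W^i=-\Gamma^i_{jk}(W)\,Q(W^j,W^k),\qquad\Gamma(0)=0.
\end{equation}

\subsection{Decay estimates}
The next proposition is a standard use of the vector field method. The weight produces a good bulk term, in the manner of Alinhac \cite{Alinhac}.

\begin{proposition}\label{exterior}
If $R$ is large, then in $\{u\leq-R\}$ we have, for every $I$,
\[
|Z^IW|\leq C_I\,r^{-\frac12}|u|^{\frac12-a},\qquad|L(r^{\frac12}Z^IW)|\leq C_I\,r^{-\frac12-a}.
\]
\end{proposition}

\begin{proof}
Cutting off the data of $W$ at a large radius preserves \eqref{data} uniformly. By finite speed of propagation, it suffices to prove a priori bounds for solutions of \eqref{normal} which vanish for large $r$ at each time. Let
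\[
\F_k(t)=\sum_{|I|\leq k}\int_{r\geq t+R}|u|^{2a}|\partial Z^IW|^2dx.
\]
By \eqref{data} and the equation, $\F_k(0)\les_kR^{2(a-a_0)}$. Since $a>\frac12$, integration from $r=\infty$ gives
\[
\int_{r\geq t+R}|u|^{2a-2}|V|^2dx+\sup_{r\geq t+R}\ r|u|^{2a-1}\int|V|^2d\theta\les\int_{r\geq t+R}|u|^{2a}|\partial_rV|^2dx.
\]
In particular
\begin{equation}\label{KS}
|Z^IW|\les r^{-\frac12}|u|^{\frac12-a}\F_{|I|+1}^{\frac12}.
\end{equation}

Suppose that $|Z^JW|\leq Cr^{-1/2}$ for $|J|\leq\frac k2+1$. The fields $Z$ preserve the null form. So \eqref{normal} and \eqref{vf} give, for $|I|\leq k$,
\[
|\Box Z^IW|\les\sum_{|J|\leq k}\Big(\frac{|\pb Z^JW|}{r|u|}+\frac{|\partial Z^JW|}{r^2}+\frac{|Z^JW|}{r^2|u|}\Big).
\]
The multiplier $|u|^{2a}\partial_t$ gives
\[
\F_k'+2a\sum_{|I|\leq k}\int|u|^{2a-1}|\pb Z^IW|^2dx\leq2\sum_{|I|\leq k}\int|u|^{2a}|\Box Z^IW||\partial_tZ^IW|dx.
\]
We absorb the terms with $\pb$ by Cauchy-Schwarz, and use the Hardy inequality above on the terms without a derivative. This leaves $\F_k'\les(t+R)^{-2}\F_k$, so $\F_k(t)\les\F_k(0)$.

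For $k=6$ and $C=1$, \eqref{KS} improves the assumption when $R$ is large. A continuity argument therefore bounds $\F_6$. For $k\geq7$ the assumption follows from the bound on $\F_{k-1}$. This proves the first estimate.

For $V=Z^IW$ we now have
\[
\Lb L(r^{\frac12}V)=-r^{\frac12}\Box V+r^{-\frac32}(\partial_\theta^2+\tfrac14)V=O\big(v^{-2}|u|^{\frac12-a}\big).
\]
We integrate along the incoming null ray from $t=0$, where $L(r^{1/2}V)=O(v^{-1/2-a_0})$. Since $a<\frac32$, this gives the second estimate.
\end{proof}

Since $\frac12+a>1$, each $r^{1/2}Z^IW$ converges along outgoing null rays. So the radiation field exists and is smooth in the exterior region.

\subsection{Removing the tail}
We translate time so that the data are given at $t=R+10$. The exterior region becomes $\{u\leq10\}$. This changes neither the span of the fields $Z$ nor, after a slight increase of $\kappa$, the statement of Theorem \ref{main}. We keep these coordinates for the rest of the paper.

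Let $\chi(u)$ be smooth, with $\chi=0$ for $u\leq1$ and $\chi=1$ for $u\geq2$. Define
\[
\widehat\phi=\exp_p(\chi W)\ \text{ for }u\leq10,\qquad\widehat\phi=\phi\ \text{ for }u\geq2.
\]
With $\mathcal L=L+\frac1{2r}$ we have $\Box(\chi W)=\chi\Box W-2\chi'\mathcal LW$.

Consider the strip $1\leq u\leq10$ with coordinates $(u,\theta,r)$. The fields $Z$ are combinations of $\partial_u,\partial_\theta,r\partial_r$ with coefficients smooth in $(u,\theta,1/r)$, and conversely. Hence $[\mathcal L,Z]$ is such a combination of $\mathcal L$ and the operators $r^{-2}Z$. Proposition \ref{exterior} then gives, in the strip,
\begin{equation}\label{strip1}
|Y^I(\chi W)|\les v^{-\frac12},\qquad|Y^I\cP(\chi W)|\les v^{-a}.
\end{equation}
There $v\approx e^{2s}$, and the strip meets $\{s\}\times\HH$ in a set of area $O(e^s)$. By the chain rule, for all $I$ and $k$,
\begin{equation}\label{strip2}
\|Y^I(\widehat\phi-p)\|_{H^k(\HH\cap\{u\leq10\})}\les e^{-\frac s2},\qquad
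\|Y^I\cP\widehat\phi\|_{H^k(\HH\cap\{u\leq10\})}\les e^{-(\frac12+2b)s}.
\end{equation}

\section{The analysis in the interior region 1: small energy on the hyperbolic plane}

\subsection{Set-up}
We fix a large number $s_*$, depending on $\phi$.

\begin{definition}
Let $J\subset[s_*,\infty)$ be an interval. A smooth map $\Phi:J\times\HH\to\M$ is \emph{admissible} if it equals $\widehat\phi$ in $\{u\leq10\}$ and is a wave map in $\{u\geq2\}$. For such a map we write
\[
w=\Phi-p,\qquad\be=\tfrac12\big(|\partial_sw|^2+|\nabla w|^2\big),\qquad\E(s)=e^{-s}+\int_{\HH}\be.
\]
\end{definition}

The function $w(s)$ has compact support. In $\{u\geq2\}$ the vector $\cP w$ is normal to $\M$, so $\partial_sw\cdot\cP w=0$ there. By \eqref{strip2},
\[
\frac d{ds}\int_{\HH}\be=-\|\partial_sw\|_{L^2}^2+O\big(e^{-(1+2b)s}\big).
\]
If $s_*$ is large, every admissible map therefore satisfies
\begin{equation}\label{monotone}
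\E'(s)\leq-\|\partial_sw(s)\|_{L^2(\HH)}^2.
\end{equation}

\begin{proposition}\label{core}
There are constants $\delta_0,C_*>0$, depending only on $\phi$ and $a$, with the following property. Let $\Phi$ be admissible on $[s_0,s_0+1]$, with $\E(s_0)=\delta^2\leq\delta_0^2$. Then $\Phi$ extends to an admissible map on $[s_0,\infty)$, and
\begin{equation}\label{core1}
|Z^Iw|\leq C(I,\Phi)\,v^{-\frac12}u^{-b}.
\end{equation}
As $r\to\infty$, each $r^{1/2}Z^Iw$ converges locally uniformly in $(u,\theta)$. The limit $\Psi_\Phi$ of $r^{1/2}w$ is smooth, takes values in $T_p\M$, and satisfies
\begin{equation}\label{core2}
\int_2^\infty\!\!\int_0^{2\pi}u\,|\partial_u\Psi_\Phi|^2\,d\theta\,du\leq C_*e^{s_0}\delta^2.
\end{equation}
If $a>1$, then $\tau w$ has a limit as $u\to\infty$.
\end{proposition}

The proof occupies the rest of the section. We call a point $q$ \emph{inner} if $u(q)\geq3$. By \eqref{boxes}, $B_q^+\subset\{u>2\}$ for inner points, and $B_q^+\subset\{u<10\}$ for all other points.

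\subsection{Global existence}
To extend $\Phi$, we replace $\widehat\phi$ by $\phi$ in $\{u\leq2\}$ and solve \eqref{WM} forward in $s$. By finite speed of propagation the solution equals $\phi$ in $\{u\leq10\}$. So only a compact part of each slice is unknown, and the classical local theory applies.

Suppose that the maximal time $s_1\geq s_0+1$ is finite, and let $q$ be an inner point with $s(q)=s_1$. By \eqref{boxes} and \eqref{monotone}, $B_q^-$ lies in the region of existence and $\eps_q\les\delta$. The map $\phi'$ of Lemma \ref{local} agrees with $\Phi$ in $B_q\cap\{s<s_1\}$. Hence $\Phi$ is smooth up to $s=s_1$ and can be continued. This is a contradiction.

\subsection{Decay of the energy}
In this subsection the constants are independent of $\Phi$ and $s_0$. Put $\sigma=s-s_0$, $\psi=e^{\sigma/2}w$ and
\[
\K(\sigma)=\frac12\int_{\HH}|\partial_\sigma\psi|^2+|\nabla\psi|^2-\frac14|\psi|^2.
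\]
By \eqref{poincare} and a direct computation,
\begin{equation}\label{K}
\K\geq\tfrac12\|\partial_\sigma\psi\|_{L^2}^2,\qquad e^\sigma\int_{\HH}\be\les\K+\|\psi\|_{L^2}^2,\qquad\K'=e^\sigma\int_{\HH}\big(\partial_sw+\tfrac12w\big)\cdot\cP w.
\end{equation}

Lemma \ref{local}(b) needs test functions which are smooth in time, so we average. Take $0\leq\zeta\in C_c^\infty(-1,1)$ with $\sum_{n\in\mathbb Z}\zeta(\sigma-n)=1$. For $n\geq2$ let $\K_n=\int\zeta(\sigma-n)\K\,d\sigma$. Then
\[
\K_{n+1}-\K_n=\int\widetilde\zeta(\sigma-n)\K'\,d\sigma,\qquad\widetilde\zeta(\sigma)=\int_{\sigma-1}^\sigma\zeta\ \in C_c^\infty(-1,2).
\]
We insert \eqref{K} and the partition of unity. The term with $\partial_sw$ and the points which are not inner involve only the strip. By \eqref{strip2} and $e^{-s_0}\leq\delta^2$, they contribute $O(\delta^2e^{-2bn})$. By Lemma \ref{local}(b), an inner point contributes $O(e^n\eps_q^2\|w\|_{H^1(B_q)})$.

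Put $h_n=\E(s_0+n)$. For the points which occur, \eqref{monotone} and \eqref{poincare} give $\sum_q\eps_q^2\les h_{n-2}$ and $\|w\|_{H^1(B_q)}\les h_{n-2}^{1/2}$. Therefore
\begin{equation}\label{Kn}
|\K_{n+1}-\K_n|\les e^nh_{n-2}^{\frac32}+\delta^2e^{-2bn},\qquad n\geq2.
\end{equation}

We claim that, for a large constant $A$ and for $A^{3/2}\delta_0\leq1$,
\begin{equation}\label{energydecay}
h_n\leq A\delta^2(1+n)^2e^{-n}\qquad\text{for all }n\geq0.
\end{equation}
This holds for $n=0$. Suppose that it holds for all indices less than $n$. On $[0,3]$ we have $\K\les\delta^2$ by \eqref{monotone}. Summing \eqref{Kn} gives $\K_j\les\delta^2(1+A^{3/2}\delta)\les\delta^2$ for $2\leq j\leq n$. Hence
\begin{equation}\label{Kbound}
\int_j^{j+1}\K\,d\sigma\les\delta^2\qquad\text{for }0\leq j<n.
\end{equation}
By \eqref{K}, $\|\psi(\sigma)\|_{L^2}\les\delta(1+n)$ for $\sigma\leq n$. Using \eqref{K} again,
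\[
h_n\leq\int_{n-1}^n\E(s_0+\sigma)\,d\sigma\les\delta^2(1+n)^2e^{-n}.
\]
The constant does not depend on $A$, so the induction closes. In particular \eqref{Kbound} holds for all $j$.

\subsection{Estimates on three derivatives}
From here on the constants may depend on $\Phi$. Let $D(s)=\|dw\|_{H^2([s_0,s]\times\HH)}$, and let $s\geq s_0+1$. If $B_q$ meets $[s,s+\rho]\times\HH$, then $B_q^-\subset[s_0,s]\times\HH$ by \eqref{boxes}. We use Lemma \ref{local}(a) at the inner points and \eqref{strip2} at the others, and sum the squares. This gives $D(s+\rho)\leq CD(s)+C$. So, with $\Sigma_n=[n,n+1]\times\HH$,
\begin{equation}\label{rate}
\|w\|_{H^3(\Sigma_n)}\les e^{\gamma n}
\end{equation}
holds for some finite $\gamma$.

In particular $M_q\les e^{Cs(q)}$. By \eqref{energydecay}, $\eps_q\les s(q)e^{-s(q)/2}$. Hence
\[
\beta_q=\eps_q\log(2M_q/\eps_q)\les e^{-\frac13s(q)}.
\]
So Lemma \ref{local}(c) applies at all inner points with $s(q)$ large. It provides functions $z_q$ with $\cP z_q=\cP w$ in $B_q$. For large $s$ define $z=\sum_{q\text{ inner}}\chi_qz_q$. Then
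\[
f:=\cP(w-z)=\sum_{q\text{ not inner}}\chi_q\cP w-\sum_{q\text{ inner}}[\cP,\chi_q]z_q.
\]
The commutators are of first order. So whenever \eqref{rate} holds with exponent $\gamma$,
\[
\|z\|_{H^3(\Sigma_n)}+\|f\|_{H^2(\Sigma_n)}\les e^{(\gamma-\frac13)n}+e^{-\frac n2}.
\]
We apply \eqref{linear} to $w-z$, and recover its second and third $s$-derivatives from its equation. It follows that \eqref{rate} holds with $\gamma$ replaced by $\max(\gamma-\frac13,-\frac25)$. After finitely many repetitions,
\begin{equation}\label{H3}
\|w\|_{H^3(\Sigma_n)}\les e^{-\frac25n}.
\end{equation}

\subsection{Commutation with vector fields}
Let $\langle\cdot,\cdot\rangle$ denote contraction with $-ds^2+h$. Then
\[
\cP w=-\II(\Phi)\langle dw,dw\rangle+F,
\]
where $F$ is supported in $\{1\leq u\leq2\}$. By \eqref{strip1} and \eqref{strip2}, $\|Y^IF\|_{H^2(\HH)}\les e^{-(1/2+2b)s}$.

The space $H^2(\HH)$ is an algebra, and $w(s)$ is bounded in it by \eqref{H3}. So
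\[
\|\cP w\|_{H^2(\HH)}\les X[w]^2+e^{-(\frac12+2b)s},\qquad\int_n^{n+1}X[w]^2ds\les e^{-\frac45n}.
\]
By \eqref{linear}, $X[w]\les se^{-s/2}$.

Let $X_k=\sum_{|I|=k}X[Y^Iw]$, and assume that $X_j\les se^{-s/2}$ for $j<k$. The fields $Y$ are Killing, so the Leibniz rule gives
\[
\sum_{|I|=k}\|\cP Y^Iw\|_{H^2(\HH)}\les se^{-\frac s2}X_k+s^2e^{-s}+e^{-(\frac12+2b)s}.
\]
By \eqref{linear} and Gronwall's inequality, $X_k\les se^{-s/2}$. By induction and \eqref{poincare}, for every $I$,
\begin{equation}\label{logdecay}
|Y^Iw|\les se^{-\frac{s+y}2}\leq v^{-\frac12}\log v.
\end{equation}

\subsection{The inversion and the sharp estimates}
By \eqref{logdecay}, $W=\exp_p^{-1}\Phi$ is defined for large $s$ and obeys the same bounds. Let $\vartheta(s)$ be a cutoff which is supported in this range and equals $1$ for all larger $s$ beyond a unit interval. Put $V=Y^I(\vartheta W)$. It is smooth in the cone and vanishes for $u\leq1$. We use the cubic equation \eqref{normal} in $\{u\geq2\}$ and \eqref{strip1} in $\{u\leq2\}$ to get
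\[
|\cP V|\les v^{-\frac{11}8}+\mathbf 1_{\{u\leq2\}}v^{-a}.
\]

The inversion $(\tilde t,\tilde x)=\tau^{-2}(-t,x)$ maps our cone onto $\{|\tilde x|<-\tilde t\}$. It satisfies
\[
\varrho:=\tilde t^2-|\tilde x|^2=\frac1{uv},\qquad|\tilde t|=\frac1{2u}+\frac1{2v}\approx\frac1u.
\]
The function $\widetilde V=\tau V$ vanishes for $\tilde t\leq-1$. By the conformal covariance of $\Box$ in $2+1$ dimensions, $\widetilde\Box\widetilde V=\tau^5\Box V=-\tau^3\cP V$. Hence
\[
|\widetilde\Box\widetilde V|\les|\tilde t|^{-\frac{11}8}\varrho^{-\frac18}+\varrho^{-(\frac32-a)}.
\]
Lemma \ref{kernel} gives $|\widetilde V|\les u^{1/2-b}$, that is, $|V|\les v^{-1/2}u^{-b}$. It also shows that $\widetilde V$ is continuous up to the boundary of the cone away from the vertex, and at the vertex when $a>1$. This means that $r^{1/2}V$ converges as $r\to\infty$, locally uniformly in $(u,\theta)$, and that $\tau V$ converges as $u\to\infty$ when $a>1$.

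Each $\partial_\alpha$ is a combination of the fields $Y$ with coefficients $\pm x^\beta/\tau^2$. These coefficients are $O(u^{-1})$, they converge as $r\to\infty$, and their span is invariant under the fields $Y$. Also $w=W+O(|W|^2)$ is a smooth function of $W$. So we obtain \eqref{core1} and all the assertions on limits. The function $\Psi_\Phi$ is smooth because $\partial_t=\partial_u$ in the coordinates $(u,\theta,r)$.

In these coordinates $S=u\partial_u+r\partial_r$. Thus $r\partial_r(r^{1/2}w)$ converges as $r\to\infty$. Its limit is zero, since $r^{1/2}w$ is bounded. Therefore, as $\sigma\to\infty$ with $(u,\theta)$ fixed,
\[
(\sinh y)^{\frac12}\partial_\sigma\psi=e^{-\frac{s_0}2}S(r^{\frac12}w)\longrightarrow e^{-\frac{s_0}2}\,u\,\partial_u\Psi_\Phi.
\]
On a slice we have $|dy|=du/u$. By Fatou's lemma, \eqref{K} and \eqref{Kbound}, the left side of \eqref{core2} is at most $2e^{s_0}\liminf_{\sigma\to\infty}\K\leq C_*e^{s_0}\delta^2$. This proves Proposition \ref{core}.

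\section{The analysis in the interior region 2: solutions of arbitrary energy}

\subsection{Concentration on finitely many rays}
In this section $w$, $\be$ and $\E$ refer to the admissible map $\widehat\phi$. By \eqref{monotone}, the limit $\E_\infty=\lim\E(s)$ exists and $\int_{s_*}^\infty\|\partial_sw\|_{L^2}^2ds<\infty$.

\begin{proposition}\label{concentration}
There is $y_0$, depending only on $E[\phi]$ and $\M$, such that
\begin{equation}\label{far}
\lim_{s\to\infty}\int_{s-2}^s\int_{y\geq y_0+1}\be=0.
\end{equation}
Let $T_n\to\infty$ and $\phi_n(t,x)=\phi(T_nt,T_nx)$. Then $S\phi_n\to0$ in $L^2_{\rm loc}(\{t>r\})$. After passing to a subsequence, there is a finite set $\V\subset\{|\ell|\leq\tanh y_0\}$ such that:
\begin{itemize}
\item[(i)] $\phi_n\to p$ in $H^1_{\rm loc}$ of the cone $\{t>r\}$ minus the rays $\{x=\ell t\}$, $\ell\in\V$.
\item[(ii)] The measures $|\partial\phi_n|^2dxdt$ converge locally in the cone to a measure with positive density on each of these rays.
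\item[(iii)] $\V$ is empty only if $\E_\infty=0$.
\end{itemize}
\end{proposition}

\begin{proof}
The rescaling is a translation in $s$ by $\log T_n$, so $S\phi_n\to0$. Along a subsequence the translates of $\be$ converge to a Radon measure on $\R\times\HH$. In $\{u\geq2\}$ we have $\partial_s\be=\dv(\partial_sw\cdot\nabla w)-|\partial_sw|^2$. So the limit has the form $ds\otimes\mu$.

The flux of the usual energy through a hyperboloid is at most $E[\phi]$. Explicitly,
\begin{equation}\label{flux}
\int_{\HH}\frac{e^y}4|\partial_s\phi-\partial_y\phi|^2+\frac{e^{-y}}4|\partial_s\phi+\partial_y\phi|^2+\frac{\cosh y}2\frac{|\partial_\theta\phi|^2}{\sinh^2y}\leq E[\phi].
\end{equation}
Together with \eqref{strip2} this gives, for every $y_1\geq0$,
\begin{equation}\label{tight}
\int_{y\geq y_1}\be\leq4E[\phi]e^{-y_1}+C\|\partial_sw\|_{L^2}^2+Ce^{-s}.
\end{equation}
Hence $\mu(\HH)=\E_\infty$ and $\mu(\{y>y_1\})\leq4E[\phi]e^{-y_1}$.

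Let $q=(s,\xi)$, and use the chart at $q$ with a small parameter $\rho$. In this chart $\limsup\|\partial\phi_n\|_{L^2(B^-)}^2$ is at most an absolute constant times the $\mu$-measure of the ball of radius $10\rho$ about $\xi$. So there is $\eps_2>0$, depending only on $\M$, such that Lemma \ref{compact} applies near $q$, with $X=S$, whenever $\mu(\{\xi\})<\eps_2$. The remaining points $\xi$ form a finite set $\Xi$. It lies in $\{y\leq y_0\}$ if we choose $y_0\geq1$ with $4E[\phi]e^{-y_0}<\eps_2$.

Passing to a subsequence, $\phi_n$ converges weakly in $H^1_{\rm loc}$, and strongly away from $\R\times\Xi$. The limit is a map $\phi_\infty:\HH\to\M$ which is weakly harmonic outside $\Xi$. Points have zero capacity, so it is weakly harmonic on all of $\HH$.

We show that $\phi_\infty=p$. Identify $\HH$ conformally with the unit disc $\{|z|<1\}$. Each $w(s)$ has compact support, so $\phi_\infty-p\in H_0^1$. By \eqref{flux},
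\[
\int_{|z|<1}\frac{|\nabla_z\phi_\infty|^2}{1-|z|}\,dz<\infty.
\]
Let $\chi_\eta$ be a cutoff which passes from $0$ to $1$ as $1-|z|$ goes from $\eta$ to $2\eta$. By Cauchy-Schwarz, $\int|\nabla_z\phi_\infty||\nabla_z\chi_\eta|\,dz\to0$ as $\eta\to0$. So the extension of $\phi_\infty$ by $p$ is weakly harmonic on $\R^2$. It is smooth by H\'elein's theorem \cite{Helein}, and it is constant by unique continuation \cite{Aronszajn}.

Thus $\mu$ is carried by $\Xi$. The lines $\R\times\Xi$ are the required rays, and (i)--(iii) follow. Since $T_n$ was arbitrary, \eqref{tight} gives \eqref{far}.
\end{proof}

By the local energy inequality, (i) implies that $\partial\phi_n(t)\to0$ in $L^2_{\rm loc}$ away from the rays, locally uniformly in $t$. In particular, for every compact set $K\subset\{\tanh y_0<|x|<1\}$,
\begin{equation}\label{annulus}
\lim_{T\to\infty}\int_{TK}|\partial\phi(T)|^2dx=0.
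\end{equation}

\subsection{Cutting out the solitons}
Let $\kappa=\tanh(y_0+1)$, and choose $\kappa'\in(\kappa,1)$ with $1-\kappa'\leq\frac12e^{-4}(1-\kappa^2)$. For large $T$ define $U_T$ and $s_T$ by
\[
U_T=(1-\kappa)T,\qquad e^{2s_T}=(1-\kappa^2)T^2.
\]

\begin{proposition}\label{surgery}
For large $T$ there is a smooth wave map $\phi_T$ on $\{t\geq T\}$ which equals $\phi$ in $\{u\leq U_T\}$ and satisfies \eqref{decay} with $U=\infty$. It has a smooth radiation field $\Psi_T$, with $r^{1/2}\partial_t\phi_T\to\partial_u\Psi_T$, and
\begin{equation}\label{leak}
\lim_{T\to\infty}\iint_{u\geq U_T}|\partial_u\Psi_T|^2\,d\theta\,du=0.
\end{equation}
\end{proposition}

\begin{proof}
We rescale by $T$ and apply Lemma \ref{extension} to the annulus $\{\kappa\leq|x|\leq\kappa'\}$. By \eqref{annulus} and Theorem \ref{small}, we obtain a smooth wave map $\phi_T'$ on $\R^{2+1}$ with $E[\phi_T']\to0$. It has the same data as $\phi$ on $\{t=T,\ \kappa T\leq r\leq\kappa'T\}$. So the two maps agree in the domain of dependence of this annulus,
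\[
\mathcal D=\big\{(1-\kappa')T\leq u\leq(1-\kappa)T,\quad(1+\kappa)T\leq v\leq(1+\kappa')T\big\}.
\]

Consider the slab $s_T-2\leq s\leq s_T$. Since $uv=e^{2s}$, our choice of $\kappa'$ ensures that the part of the slab where $(1+\kappa)T\leq v\leq(1+\kappa')T$ lies in $\mathcal D$. We can therefore define an admissible map on the slab by
\[
\Phi_T=\phi_T'\ \text{ for }v\leq(1+\kappa')T,\qquad\Phi_T=\widehat\phi\ \text{ for }v\geq(1+\kappa)T.
\]
After rescaling by $T$, the first region is a fixed compact subset of the cone. The second region lies in $\{y\geq y_0+1\}$. By $E[\phi_T']\to0$ and \eqref{far}, the integral of the energy $\E$ of $\Phi_T$ over $[s_T-2,s_T]$ tends to zero. By \eqref{monotone}, its value $\delta_T^2$ at $s_0=s_T-1$ tends to zero too. So Proposition \ref{core} applies to $\Phi_T$.

On the slice $s=s_T$, the set $\{v\geq(1+\kappa)T\}$ coincides with $\{u\leq U_T\}$. By finite speed of propagation, $\Phi_T=\widehat\phi$ in $\{s\geq s_T,\ u\leq U_T\}$. Also $\{t\geq T,\ u\geq U_T\}\subset\{s\geq s_T\}$. So on $\{t\geq T\}$ we may set $\phi_T=\phi$ for $u\leq U_T$ and $\phi_T=\Phi_T$ for $u\geq U_T$.

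The decay and the radiation field of $\phi_T$ come from Propositions \ref{exterior} and \ref{core}, which together cover all but a compact set. By \eqref{core2}, the integral in \eqref{leak} is at most $C_*U_T^{-1}e^{s_T}\delta_T^2\les\delta_T^2$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Since $U_T\to\infty$, Proposition \ref{surgery} proves assertion (1). Moreover $\Psi=\Psi_T$ for $u\leq U_T$.

\medskip

We turn to (2). By \eqref{vf}, $r^{1/2}|\partial\phi_T|\les u_+^{-1-b}$ and $r^{1/2}\pb\phi_T\to0$ along outgoing rays. Dominated convergence in $(u,\theta)$ gives
\begin{equation}\label{radconv}
\lim_{t\to\infty}\Big\|\partial\phi_T(t)-r^{-\frac12}\partial_u\Psi_T(t-r,\theta)\big(1,-\tfrac xr\big)\Big\|_{L^2(\R^2)}=0.
\end{equation}
So $E[\phi_T]=\iint|\partial_u\Psi_T|^2$. Restricting \eqref{radconv} to $\{u\leq U_T\}$ and letting $T\to\infty$, we see that $\iint|\partial_u\Psi|^2\leq E[\phi]$.

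Let $\phi_L$ be the free wave given by Lemma \ref{friedlander} for $G=\partial_u\Psi$. For each fixed $U$, \eqref{radconv} shows that $\partial(\phi-\phi_L)(t)\to0$ in $L^2(\{u\leq U\})$. On the other hand, by \eqref{leak},
\[
\frac12\int_{r\geq\kappa T}|\partial\phi(T)|^2dx\leq E[\phi_T]\leq\iint|\partial_u\Psi|^2+o(1).
\]
We subtract the energy in $\{u\leq U\}$. It follows that the energy of $\phi(T)$ in $\{U\leq u\leq U_T\}$ is at most $\iint_{u\geq U}|\partial_u\Psi|^2+o(1)$. The same is true of $\phi_L$. Letting $U\to\infty$ proves \eqref{nonull}. As a consequence,
\begin{equation}\label{inside}
\lim_{t\to\infty}\frac12\int_{r\leq\kappa t}|\partial\phi(t)|^2dx=E[\phi]-E[\phi_L].
\end{equation}

\medskip

It remains to prove (3). If $\E_\infty=0$, Proposition \ref{core} applies to $\widehat\phi$ itself. Then \eqref{decay} holds with $U=\infty$, and \eqref{radconv} holds for $\phi$. This is the second alternative.

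Suppose that $\E_\infty>0$. Take $\phi_n$ and $\ell\in\V$ from Proposition \ref{concentration}. Choose $r_0$ so small that the tube
\[
\mathcal T=\{1\leq t\leq2,\ |x-\ell t|\leq r_0\}
\]
lies in $\{r<\kappa t\}$ and meets no other ray. Let $X=\partial_t+\ell\cdot\nabla$. The field $X-t^{-1}S$ vanishes on the ray, and $\partial\phi_n\to0$ away from the ray. Hence
\begin{equation}\label{Xzero}
X\phi_n\to0\quad\text{in }L^2(\mathcal T).
\end{equation}
By the Hardy-Littlewood maximal inequality there are times $t_n\in[\frac54,\frac74]$ with
\[
\sup_{0<\lambda<1/4}\ \frac1\lambda\int_{\mathcal T\cap\{|t-t_n|<\lambda\}}|X\phi_n|^2\longrightarrow0.
\]

By Proposition \ref{concentration}(ii) and the local energy inequality, a fixed amount of the energy of $\phi_n(t_n)$ concentrates at $\ell t_n$. Fix a small $\eta>0$. Among the discs with centre in $\{|x-\ell t_n|\leq r_0/2\}$ on which $\phi_n(t_n)$ has energy $\eta$, take one of least radius $\lambda_n$, and call its centre $x_n$. Then $\lambda_n\to0$ and $x_n-\ell t_n\to0$.

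At $t=0$ the maps $\phi_n(t_n+\lambda_nt,x_n+\lambda_nx)$ have energy at most $\eta$ on every unit disc in an expanding region. If $\eta$ is small, Lemma \ref{compact} applies in every spatial translate of $B$. So a subsequence converges in $H^1_{\rm loc}(\{|t|<1\})$ to a weak wave map annihilated by $X$. The limit is nonconstant, because the rescaled maps have energy at least $\eta$ on $\{|x|\leq2\}$ for $|t|<1$. By H\'elein's theorem it is a soliton. Its energy is at least $E_*$ and at most the limit in \eqref{inside}. This is the first alternative. \qed

\section{The analysis in the interior region 3: resolution into solitons}\label{sec:res}

We now prove Theorem \ref{resolution}. The use of conservation laws and the Hardy space follows H\'elein \cite{Helein}, Lin-Rivi\`ere \cite{LR} and Grinis \cite{Grinis}. The extraction of profiles follows G\'erard \cite{Gerard}.

Let $A$ range over a basis of the Lie algebra of the group of which $\M$ is an orbit. These matrices are antisymmetric, and the vectors $Af$ span $T_f\M$ for $f\in\M$. So every wave map satisfies
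\begin{equation}\label{conservation}
\partial^\alpha(A\phi\cdot\partial_\alpha\phi)=0.
\end{equation}
There are also functions $e_A\in C_c^\infty(\R^m;\R^m)$ such that
\begin{equation}\label{frame}
\xi=\sum_A(Af\cdot\xi)\,e_A(f)\qquad\text{for }f\in\M,\ \xi\in T_f\M.
\end{equation}

Take $\phi_n$ and $\V$ from Proposition \ref{concentration}, and fix $\ell\in\V$. We use the coordinates $(t,x')$ with $x'=\Lambda_\ell(x-\ell t)$, in which $X$ is the time derivative. In this section $\nabla$, $\dv$ and $\Delta$ refer to $x'$. Let $\chi(x')$ be a cutoff which equals $1$ near $0$ and is supported in the tube $\mathcal T$. For $1\leq t\leq2$ put
\[
f_n=p+\chi(\phi_n-p),\qquad J(f)=(Af\cdot\nabla f)_A,\qquad J_n=J(f_n).
\]
The functions $f_n-p$ are bounded in $L^\infty$ and in $L^\infty H^1$. They tend to zero in $H^1$ away from $x'=0$. By \eqref{Xzero}, $Xf_n\to0$ in $L^2L^2$. Also $J_n\to0$ in $L^2L^{3/2}$, and hence in $L^2H^{-1}$.

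\subsection{The currents are almost divergence free}
\begin{lemma}\label{PS}
$\dv J_n\to0$ in $L^2_{\rm loc}\big((1,2);H^{-1}(\R^2)\big)$.
\end{lemma}

\begin{proof}
In the new coordinates $\Box=\Delta-X^2+2X\,\ell'\cdot\nabla$, where $\ell'=\Lambda_\ell\ell$. The spacetime current of $f_n$ differs from $\chi$ times that of $\phi_n$ by $o(1)$ in $L^2L^2$. So \eqref{conservation} gives
\begin{equation}\label{divJ}
\dv J_n=XG_n+o(1)\quad\text{in }L^2H^{-1},\qquad\text{with }G_n\text{ bounded in }L^2L^2.
\end{equation}

We use inhomogeneous Littlewood-Paley projections $P_k$, $k\geq0$, and drop the index $n$ for a moment. For $K\geq10$ define
\[
J^K=\sum_{k\geq0}P_kJ(f_{\leq k+K}).
\]
In $P_k\big(J(f)-J(f_{\leq k+K})\big)$ both factors have frequency at least $2^{k+K-5}$. By Bernstein's inequality its $L^2$ norm is
\[
\les2^k\|\nabla f\|_{L^2}\sum_{j\geq k+K-5}2^{-j}\|\nabla P_jf\|_{L^2}.
\]
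Using the bounds on $f$ in $L^\infty$ and on $\nabla f$ in $L^2$, we also have
\[
2^{-k}\|XJ(f_{\leq k+K})\|_{L^2}\les\sum_{j\leq k+K}2^{j-k}\|P_jXf\|_{L^2}.
\]
Taking $\ell^2$ norms in $k$, we get at each time
\[
\|J-J^K\|_{L^2}\les2^{-K},\qquad\|XJ^K\|_{H^{-1}}\les2^K\|Xf\|_{L^2}.
\]

Let $0\leq\zeta\in C_c^\infty(1,2)$, and test \eqref{divJ} against $g_n=\zeta(t)(1-\Delta)^{-1}\dv J_n^K$. This function is bounded in $L^2H^1$, and
\[
\|Xg_n\|_{L^2L^2}\les\|J_n^K\|_{L^2H^{-1}}+\|XJ_n^K\|_{L^2H^{-1}}\les2^{-K}+o(1).
\]
Therefore $\limsup_n\int\zeta\|\dv J_n\|_{H^{-1}}^2dt\les2^{-K}$. We conclude by letting $K\to\infty$.
\end{proof}

\subsection{Extraction of the solitons}
After passing to a subsequence, we can choose one time $t_*\in[\frac54,\frac74]$ at which, for every $\ell\in\V$,
\[
\|\dv J_n\|_{H^{-1}}+\|Xf_n\|_{L^2}\to0,\qquad\nabla f_n\to0\ \text{ in }L^2\text{ away from }x'=0.
\]
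We work at this time. Note that $J_n\to0$ in $L^1$.

Let $V_n$ be the divergence free part of $J_n$. Treating high and low frequencies separately, we get
\[
\|J_n-V_n\|_{L^2}\les\|\dv J_n\|_{H^{-1}}+\|J_n\|_{L^1}\to0.
\]
The curl of $J_n$ is a sum of Jacobians of components of $f_n$. By Lemma \ref{hardy}(1), $\nabla V_n$ is bounded in $L^1$.

A \emph{frame} is a sequence of centres $x_n'$ and scales $\lambda_n$. The limit of a sequence $F_n$ in a frame is the weak $L^2$ limit of $\lambda_nF_n(x_n'+\lambda_n\,\cdot\,)$, along a subsequence.

Suppose that $J_n$ has a nonzero limit in some frame. Since $J_n\to0$ in $L^1$, and in $L^2$ away from the origin, we must have $\lambda_n\to0$ and $x_n'\to0$. So the maps $f_n(x_n'+\lambda_n\,\cdot\,)$ converge, weakly in $H^1_{\rm loc}$ and almost everywhere, to a finite energy map $\omega:\R^2\to\M$. The limit of $J_n$ is $J(\omega)$. It is also the limit of $V_n$, so it is divergence free and of bounded variation. By \eqref{frame}, $\omega$ is weakly harmonic, hence smooth. It is nonconstant, so $\|J(\omega)\|_{L^2}^2\gtrsim E_*$.

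Assume that we have found $N\geq0$ such frames, pairwise orthogonal in the sense of \eqref{orth}. Put
\[
R_n^N=V_n-\sum_{j=1}^N\frac1{\lambda_n^j}J(\omega_j)\Big(\frac{\cdot-x_n'^{\,j}}{\lambda_n^j}\Big).
\]
This sequence has bounded total variation, and its limit is zero in each of the $N$ frames. If it does not tend to zero in $L^2$, Lemma \ref{hardy}(2) provides a frame in which its limit is nonzero. The new frame is then orthogonal to the previous ones. So the limit of $R_n^N$ in it is also the limit of $J_n$, and we obtain $\omega_{N+1}$.

By orthogonality, $\sum_j\|J(\omega_j)\|_{L^2}^2\leq\limsup\|J_n\|_{L^2}^2$. Hence the process stops, and $R_n^N\to0$ in $L^2$ for some $N$.

By \eqref{frame}, $\nabla f_n=\sum_Ae_A(f_n)J_n^A+o(1)$ in $L^2$. In the $j$-th frame, $e_A(f_n)$ converges boundedly and almost everywhere to $e_A(\omega_j)$. By dominated convergence,
\[
\nabla f_n=\sum_{j=1}^N\frac1{\lambda_n^j}(\nabla\omega_j)\Big(\frac{\cdot-x_n'^{\,j}}{\lambda_n^j}\Big)+o(1)\quad\text{in }L^2.
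\]
Since $Xf_n\to0$, this is a decomposition of $\partial\phi_n(t_*)$ near the point $\ell t_*$ into the solitons $\omega_j^\ell$.

We do this for each $\ell\in\V$. In the rest of the disc $\{r\leq\kappa t_*\}$ the energy of $\phi_n(t_*)$ tends to zero. The energy of $\phi_L$ in $\{r\leq\kappa t\}$ tends to zero by Lemma \ref{friedlander}. In $\{r\geq\kappa t\}$ we use \eqref{nonull}. Undoing the rescaling and the time translation, we obtain Theorem \ref{resolution} with $t_n=t_*T_n-R-10$. \qed

\appendix
\section{Tools}

\subsection{Extension of data}
The following lemma rests on the mollification argument of Schoen-Uhlenbeck \cite{ScU}.

\begin{lemma}\label{extension}
Let $O\subset\R^2$ be an open disc or annulus, and let $K\subset O$ be compact. Let $(\phi_0,\phi_1)$ be smooth wave map data on $\overline O$ with $\eps=\|(\nabla\phi_0,\phi_1)\|_{L^2(O)}$ sufficiently small. Then there are smooth data $(\phi_0',\phi_1')$ on $\R^2$, equal to $(\phi_0,\phi_1)$ on $K$ and to a constant $(p',0)$ outside $O$, such that
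\[
\|(\nabla\phi_0',\phi_1')\|_{H^k(\R^2)}\les\|(\nabla\phi_0,\phi_1)\|_{H^k(O)},\qquad k=0,2.
\]
All constants depend only on $K$, $O$ and $\M$.
\end{lemma}

\begin{proof}
By Poincar\'e's inequality there is $p'\in\M$ with $\|\phi_0-p'\|_{L^2(O)}\les\eps$. Take cutoffs $\chi_1,\chi_2\in C_c^\infty(O;[0,1])$, with $\chi_1=1$ near $K$ and $\chi_2=1$ on the support of $\chi_1$. Let $\lambda(x)=\lambda_0(1-\chi_1(x))$, where $\lambda_0$ is a small constant. For a standard mollifier $\eta$, define
\[
f(x)=\int_{|z|<1}\eta(z)\,\phi_0\big(x+\lambda(x)z\big)\,dz,\qquad g=p'+\chi_2(f-p').
\]
The maps $x\mapsto x+\lambda(x)z$ are diffeomorphisms with uniform bounds. Hence $\|g-p'\|_{H^{k+1}}\les\|\nabla\phi_0\|_{H^k(O)}$.

Poincar\'e's inequality on the disc of radius $\lambda(x)$ about $x$ is scale invariant. It gives $\operatorname{dist}(f(x),\M)\les\eps$. Where $\chi_2\neq1$ we have $\lambda=\lambda_0$, so $|g-p'|\les\eps$ there. Thus $g$ takes values in a small tubular neighbourhood of $\M$. Let $\pi$ be the nearest point projection, and set
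\[
\phi_0'=\pi(g),\qquad\phi_1'=d\pi(g)(\chi_2\phi_1).
\]
The bound for $k=0$ is immediate. The bound for $k=2$ follows from the chain rule and \eqref{GN}, applied to $V=(\nabla g,\chi_2\phi_1)$.
\end{proof}

\subsection{A linear estimate in a backward cone}
\begin{lemma}\label{kernel}
Let $V$ be smooth in $\{|x|<-t\}\subset\R^{2+1}$ and vanish for $t\leq-1$. Write $\varrho=t^2-|x|^2$, and suppose that
\[
|\Box V|\les|t|^{-\frac{11}8}\varrho^{-\frac18}+\varrho^{-\gamma},\qquad0<\gamma<1,\quad\gamma\neq\tfrac12.
\]
Then $|V|\les1+|t|^{1/2-\gamma}$. Moreover $V$ extends continuously to the closed cone minus its vertex, and also to the vertex if $\gamma<\frac12$.
\end{lemma}

\begin{proof}
We have
\[
V(t,x)=-\frac1{2\pi}\int_0^{1-|t|}\int_{|z|<\lambda}\frac{\Box V(t-\lambda,x+z)}{\sqrt{\lambda^2-|z|^2}}\,dz\,d\lambda.
\]
Let $\sigma=\lambda^2-|z|^2$, and let $\vartheta\in[-\pi,\pi]$ be the angle between $x$ and $z$. Then
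\[
\varrho(t-\lambda,x+z)\geq\sigma+2(|t|\lambda-x\cdot z)\geq\sigma+c|t|\lambda\vartheta^2.
\]
For the source $\varrho^{-\gamma}$, the inner integral is therefore bounded by
\[
\int_{-\pi}^\pi\int_0^{\lambda^2}\sigma^{-\frac12}\big(\sigma+c|t|\lambda\vartheta^2\big)^{-\gamma}d\sigma\,d\vartheta\les
\begin{cases}\lambda^{1-2\gamma},&\gamma<\frac12,\\(|t|\lambda)^{\frac12-\gamma},&\frac12<\gamma<1.\end{cases}
\]
Integration in $\lambda$ gives the stated bound for this source. The other source contributes at most a constant times $\int_0^1\lambda^{-11/8}\lambda^{3/4}d\lambda<\infty$.

The same computation applies if the exponents $\frac18$ and $\gamma$ are slightly increased. So the contribution of the region $\{\varrho<\eta\}$ tends to zero with $\eta$. The convergence is uniform away from the vertex, and uniform on the whole cone if $\gamma<\frac12$. After a smooth cutoff, the rest of the source is smooth with compact support and generates a smooth function. This proves the continuity.
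\end{proof}

\subsection{Facts from linear analysis}
\begin{lemma}[Friedlander \cite{Friedlander}; see also \cite{CL}]\label{friedlander}
For every $G\in L^2(\R\times\mathbb S^1)$ there is a finite energy free wave $\phi_L$ on $\R^{2+1}$ such that
\[
\lim_{t\to\infty}\Big\|\partial\phi_L(t)-r^{-\frac12}G(t-r,\theta)\big(1,-\tfrac xr\big)\Big\|_{L^2(\R^2)}=0.
\]
In particular $E[\phi_L]=\|G\|_{L^2}^2$.
\end{lemma}

\begin{lemma}\label{hardy}
The following hold on $\R^2$.
\begin{enumerate}
\item (Coifman-Lions-Meyer-Semmes \cite{CLMS}) The Jacobian $\partial_1f\partial_2g-\partial_2f\partial_1g$ has Hardy norm at most $C\|\nabla f\|_{L^2}\|\nabla g\|_{L^2}$. Consequently its image under $\nabla^2\Delta^{-1}$ obeys the same bound in $L^1$.
\item (Ledoux \cite{Ledoux}) If $V\in L^2$ has finite total variation $\|\nabla V\|$, then
\[
\|V\|_{L^2}^2\leq C\|\nabla V\|\,\sup_{\lambda>0}\lambda\|e^{\lambda^2\Delta}V\|_{L^\infty}.
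\]
\end{enumerate}
\end{lemma}

\end{document}
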